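\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\osc}{osc}

\title{Grayson's theorem and the first singularity of stochastic curvature flows in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study embedded closed plane curves that move by curvature and by a white-in-time noise. The noise may be large, and may depend nonlinearly on both the position and the normal. We prove that the smooth embedded evolution can end in only two ways: the curve shrinks to a point, or two of its strands collide tangentially. We then determine the noises for which Grayson's theorem survives. Every embedded curve stays smooth and embedded until it shrinks to a point if and only if the noise is odd in the normal. This extends a theorem of Oaks to the stochastic setting.
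\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

Let $\Gamma_0\subset\RR^2$ be a smooth embedded oriented closed curve. Write $\theta$ for the tangent angle, $\e=(\cos\theta,\sin\theta)$ and $\n=(-\sin\theta,\cos\theta)$ for the tangent and normal, and $\kappa=\partial_s\theta$ for the curvature. We ask what becomes of $\Gamma_0$ under the stochastic curvature flow
\begin{equation}\label{eq:flow}
V\,\md t=a(z,\theta)\,\kappa\,\md t+\sum_{j=1}^m h_j(z,\theta)\circ\md W^j_t\;.
\end{equation}
Here $z\in\RR^2$ is the position, $V$ is the velocity in the direction $\n$, and the $W^j$ are independent standard Brownian motions.

\begin{assumption}\label{ass}
\begin{enumerate}
\item The functions $a,h_1,\dots,h_m$ are smooth, $2\pi$-periodic in $\theta$, and independent of $z$ outside a compact set.
\item We have $a>0$ and $a(z,\theta+\pi)=a(z,\theta)$.
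\end{enumerate}
\end{assumption}

We call the noise \emph{odd} if $h_j(z,\theta+\pi)=-h_j(z,\theta)$ for all $j$. This says that \eqref{eq:flow} does not depend on the orientation of the curve. Transport noise $h=\sigma(z)\cdot\n$ is odd, and so are nonlinear noises such as $(\sigma(z)\cdot\n)^3$. The noise $h=\sigma(z)$ that arises from the stochastic Allen--Cahn equation is not.

Without noise the answer is classical. For $a=1$, Gage and Hamilton \cite{GH86} treated convex curves, and Grayson \cite{Gra87} showed that every embedded curve stays smooth until it shrinks to a point. Building on Angenent's theory \cite{Ang90,Ang91}, Oaks \cite{Oak94} showed that shrinking to a point is the only singularity for a wide class of uniformly parabolic flows that do not depend on the orientation. See also \cite{CZ01}.

With noise, the results on smooth solutions are mostly local in time. For constant $h$, convex curves were studied in \cite{Fun99} and general hypersurfaces in \cite{DLN01,Web10}. Short-time existence with coefficients $b(\n)\sigma_j(z)$ was recently obtained in \cite{XZ26}. Global results concern weak solutions \cite{LS98,Yip98} or graphs \cite{EvR12,DG20,DHR21}. We know of no earlier result on how the smooth flow of a general closed curve ends.

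Solutions of \eqref{eq:flow} are defined in Definition~\ref{def:sol}. Let $\tau$ be the supremum of the times up to which the solution $\Gamma_t$ exists and is embedded. Our first theorem holds for every noise.

\begin{thm}\label{thm:sing}
Almost surely, the following holds for every $\Gamma_0$. If $\tau<\infty$, then $\Gamma_t$ converges in the Hausdorff distance as $t\uparrow\tau$, and one of the following occurs.
\begin{itemize}
\item[(a)] The limit is a point.
\item[(b)] The convergence is smooth, and the limit is an immersed curve with a tangential self-contact.
\item[(c)] The limit is not a point, and the convergence is smooth away from a finite non-empty set $S$. Two strands collide at each $z_0\in S$. More precisely, there are $r_n\to0$ such that the curves $r_n^{-1}(\Gamma_{\tau-r_n^2}-z_0)$ contain two disjoint arcs which converge in $\cC^1_{\mathrm{loc}}$ to two parallel, possibly equal, lines.
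\end{itemize}
\end{thm}

So a single strand never breaks on its own, however strong the noise is. Our main theorem says when collisions can be excluded.

\begin{thm}\label{thm:main}
\begin{itemize}
\item[(i)] Suppose the noise is odd. Then almost surely, for every $\Gamma_0$, either $\tau=\infty$ or $\Gamma_t$ shrinks to a point as $t\uparrow\tau$.
\item[(ii)] Suppose the noise is not odd. Then there are initial curves for which alternative (b) occurs with probability arbitrarily close to one.
\end{itemize}
\end{thm}

\begin{rmk}
If the coefficients do not depend on $z$, then $\tau<\infty$ almost surely. Indeed, the length of a counterclockwise curve then satisfies
\[
\md L=-\oint a\kappa^2\,\md s\,\md t-\sum_j\Big(\int_0^{2\pi}h_j\,\md\theta\Big)\md W^j\;,
\]
and $\oint a\kappa^2\,\md s\gtrsim1/L$. The clockwise case is the same up to the sign of the last term.
\end{rmk}

We make no claim about the shape of the curve near extinction. For noise that is not odd, we also do not decide whether (c) can have positive probability for a fixed initial curve.

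\subsection*{Notation}

Curves are smooth and immersed. They are either closed, or complete with the curvature and each of its derivatives bounded. We parametrise them as $\gamma(u)$ with $u\in\RR$, and choose $\theta$ to be a continuous real-valued function of $u$. The \emph{lift} of $\gamma$ is the curve $(\gamma,\theta)$ in $\RR^2\times\RR$. The letter $s$ always denotes arclength. We fix a bounded time interval and a realisation of $W$ outside a null set. Constants may depend on these and on the coefficients.

\subsection*{Organisation of the article}

Section~\ref{sec:strategy} explains the strategy, defines solutions and collects basic tools. Section~\ref{sec:graph} shows that an arc stays smooth as long as it is a Lipschitz graph. Theorem~\ref{thm:sing} is proved in Section~\ref{sec:sing}, and Theorem~\ref{thm:main} in Section~\ref{sec:odd}.

\section{Main strategy and the noise-free formulation}\label{sec:strategy}

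\subsection{The main difficulty}

White noise in time scales like the curvature. For example, when $a=1$ and $h$ is constant, $\md\kappa=(\kappa_{ss}+\kappa^3)\,\md t+h\kappa^2\circ\md W$. The noise therefore does not disappear in a blow-up, and it destroys the monotonicity behind the short proofs of Grayson's theorem \cite{Hui98,AB11}.

We remove the noise by its characteristics. This method goes back to \cite{LS98}. We use it in the form developed for rough PDEs in \cite{BKMZ20} and applied to curvature flows in \cite{XZ26}. Near a singularity it can no longer be applied to the whole curve, since the transformed curve may develop cusps. We apply it to barriers instead. These feel the noise only through its size at a given scale, and Brownian motion has many scales at which this size is moderate.

For odd noise, we then count intersections with auxiliary solutions, in the tradition of \cite{Ang91,Oak94,CZ01}. If the curve has $k$ branches near a singular point, then a generic solution through that point must cross it at least $k$ times. We construct such a solution that crosses it at most $k-1$ times.

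\subsection{The contact flow and the notion of solution}

On $\RR^2\times\RR$, consider the contact form $\alpha=\n\cdot\md z$ and the vector fields
\[
\Xi_j=\big(h_j\n-\partial_\theta h_j\,\e,\ \e\cdot\nabla_zh_j\big)\;.
\]
One checks that $\alpha(\Xi_j)=h_j$, and that the Lie derivative of $\alpha$ along $\Xi_j$ is $(\n\cdot\nabla_zh_j)\alpha$. Let $\Psi_{t,t'}$ be the flow of $\sum_j\Xi_j\circ\md W^j$ from time $t$ to time $t'$, where $W_t=0$ for $t<0$. Then $\Psi_{t,t'}^*\alpha=J_{t,t'}\alpha$ with $J_{t,t'}>0$. By rough path theory \cite[Chapters~10 and~11]{FV10}, for all $\ell\ge0$ and $\nu\in(\frac13,\frac12)$,
\begin{equation}\label{eq:expansion}
\Big\|\Psi_{t,t'}-\id-\sum_j\Xi_j\,(W^j_{t'}-W^j_t)\Big\|_{\cC^\ell}\lesssim|t'-t|^{2\nu}\;.
\end{equation}
If the noise is odd, then $\Psi$ commutes with the reversal $(z,\theta)\mapsto(z,\theta+\pi)$.

Let $(\gamma_t)$ be a family of curves that is continuous in $\cC^\infty$, and fix $t_1$. For $t$ close to $t_1$, the map $\Psi_{t,t_1}$ sends the lift of $\gamma_t$ to the lift of a curve $\tilde\gamma_t$. We call $(\tilde\gamma_t)$ the family \emph{in the frame at $t_1$}.

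\begin{defn}\label{def:sol}
The family $(\gamma_t)$ solves \eqref{eq:flow} if, for every $t_1$ and for $t$ near $t_1$, the family in the frame at $t_1$ is $\cC^1$ in time up to reparametrisation, with normal velocity $J_{t_1,t}^{-1}\,a\kappa$. Here $a\kappa$ is evaluated at the corresponding point of $\gamma_t$.
\end{defn}

The normal velocity is the value of $\alpha$ on the velocity of the lift. Hence the conditions in overlapping frames agree, and for smooth $W$ the definition is equivalent to \eqref{eq:flow}.

The curvatures are related by $\kappa=(A_{21}+A_{22}\tilde\kappa)/(A_{11}+A_{12}\tilde\kappa)$, where the matrix $A$ represents $D\Psi_{t_1,t}$ on $\ker\alpha$. So where $\tilde\gamma_t$ is the graph of a function $v$, it solves
\begin{equation}\label{eq:G}
v_t=G(t,x,v,v_x,v_{xx})\;,
\end{equation}
with $G=G(t,x,v,p,q)$ H\"older continuous in $t$ and smooth in the other variables. Suppose that $p$ is bounded, that $|q|\lesssim K$ with $K\ge1$, and that $K\|\Psi_{t_1,t}-\id\|_{\cC^3}$ is small. Then the formula for $\kappa$ gives
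\begin{equation}\label{eq:Gbounds}
G_q\asymp1\;,\qquad |G|+|G_x|+|G_v|+|G_p|\lesssim K\;.
\end{equation}

Writing $\tilde\gamma_t$ as a graph over the initial curve, we can apply the classical theory of fully nonlinear parabolic equations \cite[Chapter~8]{Lun95}. It gives a unique solution for a time that depends only on bounds for $\kappa$ and $\kappa_s$. The solution depends smoothly on parameters. In the frame at the initial time $t_0$, it moves by $O(t-t_0)$ in every $\cC^\ell$. It can be continued as long as the curvature and its derivatives stay bounded.

For a smooth family of solutions, the normal variation $w$ transforms into $J^{-1}w$ in a frame, and there it solves a linear parabolic equation. In particular, positive variations stay positive. Moreover, the ratio $f=w/w_0$ of two variations with $w_0>0$ is the same in all frames, and in each frame it solves an equation
\begin{equation}\label{eq:lin}
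f_t=Af_{uu}+Bf_u\;,\qquad A>0\;,
\end{equation}
whose coefficients are smooth in $u$. Finitely many frames cover a compact time interval, so the usual maximum principles apply to $f$ and $f_u$.

\subsection{Comparison and good scales}

\begin{lem}\label{lem:comparison}
Suppose that near $(x_1,t_1)$ and for $t\le t_1$, two solutions are graphs $v_0\le v_1$ with the same orientation. If $v_0=v_1$ at $(x_1,t_1)$, then $v_0=v_1$ near $(x_1,t_1)$ for $t\le t_1$. If the noise is odd, the orientations need not agree.
\end{lem}
\begin{proof}
For $t$ near $t_1$, the map $\Psi_{t,t_1}$ sends the graphs of $v_\lambda=(1-\lambda)v_0+\lambda v_1$ to graphs $\tilde v_\lambda$. It multiplies $\alpha$ by a positive function, so $\partial_\lambda\tilde v_\lambda\ge0$. Thus $\tilde v_0\le\tilde v_1$. Both solve \eqref{eq:G}, and the strong maximum principle applies. For odd noise, the reversal of a solution is a solution.
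\end{proof}

\begin{lem}\label{lem:discs}
For every $\rho>0$ there is $\delta(\rho)>0$ such that, for every properly embedded solution and $t_0\le t\le t_0+\delta(\rho)$, the curve $\Gamma_t$ lies within distance $\rho$ of $\Gamma_{t_0}$.
\end{lem}
\begin{proof}
Let $z$ be at distance more than $\rho$ from $\Gamma_{t_0}$. Consider the circle of radius $\rho/2$ about $z$, oriented counterclockwise if $z$ lies to the left of $\Gamma_{t_0}$ and clockwise otherwise. The solution starting from it stays embedded and encloses $z$ for a time $\delta(\rho)$. At a first contact with $\Gamma_t$ the two normals would agree, which Lemma~\ref{lem:comparison} forbids. Hence $z\notin\Gamma_t$.
\end{proof}

Given $M\ge1$, we call a scale $r$ \emph{good at time $t_1$} if
\[
\|\Psi_{t,t'}-\id\|_{\cC^2}\le Mr\qquad\text{for all }t,t'\in[t_1-r^2,t_1]\;.
\]
The next lemma is a form of Krylov's square root law \cite{Kry03}.

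\begin{lem}\label{lem:good}
Almost surely there is $M$ such that, at every time in the fixed interval and for every $n\ge1$, at least half of the scales $2^{-1},\dots,2^{-n}$ are good.
\end{lem}
\begin{proof}
Let $M_j(t)=2^j\osc_{[t-4^{-j},t]}W$. By \eqref{eq:expansion}, it suffices to show that $\sum_{j=1}^nM_j(t)\lesssim n$ uniformly in $t$. Let $t'\ge t$ be the next point of $4^{-n}\ZZ$. Then $M_j(t)\le2M_{j-1}(t')$ for $1\le j\le n$. Put
\[
Y_i=2^i\osc_{[t'-4^{-i},\,t'-4^{-i-1}]}W\quad(0\le i<n)\;,\qquad Y_n=M_n(t')\;.
\]
We have $M_j(t')\le\sum_{i=j}^n2^{j-i}Y_i$, and so $\sum_jM_j(t')\le2\sum_iY_i$. The $Y_i$ are independent, and $\mathbb{E}e^{Y_i}$ is uniformly bounded. Hence $\mathbb{P}(\sum_iY_i>Cn)\le8^{-n}$ for large $C$. There are $O(4^n)$ points $t'$, so the Borel--Cantelli lemma completes the proof.
\end{proof}

We fix this $M$ from now on.

\section{Regularity of graphical arcs}\label{sec:graph}

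\subsection{A barrier for the angle}

At a good scale, a nearly extremal value of the angle can be traced backwards in time to every part of the tangent line. The proof transports a standard moving bump by the contact flow.

\begin{lem}\label{lem:barrier}
For every $R\ge1$ there is $c\in(0,1)$ with the following property. Let $\omega\in(0,\pi]$, $r\le c\omega$ and $t_1-t_0\in[r^2/2,r^2]$, and suppose that $\|\Psi_{t,t_1}-\id\|_{\cC^2}\le Mr$ for $t\in[t_0,t_1]$. Let $\gamma$ be a solution, let $U$ be a bounded relatively open subset of $\RR\times[t_0,t_1]$, and let $(u_1,t_1)\in U$ and $z_1=\gamma(u_1,t_1)$. Suppose that, at points with $|\gamma-z_1|\le(R+M+2)r$,
\[
\theta\le\theta^*\ \text{ in }U\;,\qquad\theta\le\theta^*-\omega\ \text{ on the relative boundary }\partial U\;.
\]
If $\theta(u_1,t_1)\ge\theta^*-c\omega$, then for every $|\xi|\le R$ there is $(u,t_0)\in U$ with
\[
|\gamma(u,t_0)-z_1-\xi r\,\e(\theta^*)|<(M+2)r\;.
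\]
The same holds with the roles of upper and lower bounds for $\theta$ exchanged.
\end{lem}
\begin{proof}
Take $z_1=0$ and $\theta^*=0$, and suppose that the conclusion fails for some $\xi$. For $\varsigma\in[0,1]$, put $\zeta=x-(1-\varsigma)\xi$, $b=(1-\zeta^2)_+$ and
\[
\varphi(x,y,\varsigma)=e^{-\lambda\varsigma}b^3-y^2-\tfrac12e^{-\lambda}\;.
\]
The set $\{\varphi\ge0\}$ is compact, and $b$ is bounded below on it. There we have
\[
\varphi_\varsigma-A\varphi_{xx}=e^{-\lambda\varsigma}\,b\,\big(-\lambda b^2+6b(5A-\zeta\xi)-24A\big)\;.
\]
Fix $\lambda$ so large that this is at most $-c_0<0$ for all $A\in[\frac12\inf a,\sup a]$.

Let $\mu=c_1\omega$ with $c_1$ small, and take $c\le c_1$, so that $r\le\mu$. Define
\[
F(z,\theta,t)=\hat\theta+\mu\,\varphi\Big(\frac{\hat z}{r},\frac{t-t_0}{t_1-t_0}\Big)\;,\qquad(\hat z,\hat\theta)=\Psi_{t,t_1}(z,\theta)\;.
\]
We evaluate $F$ along the solution, on the part of $\overline U$ where $\varphi\ge0$. On this compact set $|\gamma|\le(R+M+2)r$. We have $F\le Mr$ where $\varphi=0$ and on $\partial U$. By our supposition, the set contains no point of $U$ at time $t_0$.

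We claim that $F\le Mr$ on the whole set. Otherwise $F$ attains its maximum at a point of $U$ with $\varphi>0$ and $-\mu\le\theta\le0$, at a time $t'>t_0$. Pass to the frame at $t'$. There $F$ becomes the function $F^\circ$ obtained by freezing $\Psi_{t,t_1}$ at $t=t'$, and $F^\circ$ is smooth in time. In the normal parametrisation, $\partial_t\tilde\gamma=a\kappa\n$ and $\partial_t\tilde\theta=(a\kappa)_s$ at time $t'$. Write a subscript $\e$ for the $z$-derivative in the direction $\e$. At the maximum,
\begin{align*}
0&=F^\circ_\e+\kappa F^\circ_\theta\;,\\
0&\le(\partial_t-a\partial_s^2)F=F^\circ_t-a\big(F^\circ_{\e\e}+2\kappa F^\circ_{\e\theta}+\kappa^2F^\circ_{\theta\theta}\big)+\kappa(a_\e+\kappa a_\theta)F^\circ_\theta\;.
\end{align*}
The bound on $\Psi$ and the inequality $r\le\mu$ give
\begin{gather*}
F^\circ_\theta=1+O(\mu)\;,\qquad F^\circ_{\theta\theta}=O(\mu)\;,\qquad|F^\circ_\e|+|F^\circ_{\e\theta}|=O(\mu/r)\;,\\
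F^\circ_{\e\e}=\mu r^{-2}\big(\varphi_{xx}+O(\mu)\big)\;.
\end{gather*}
The first relation at the maximum now gives $\kappa=O(\mu/r)$. The second gives $0\le\varphi_\varsigma-A\varphi_{xx}+O(\mu)$ with $A=a(t_1-t_0)/r^2$. This is impossible when $c_1$ is small, which proves the claim.

At $(u_1,t_1)$ the claim reads $\theta\le Mr-\frac12\mu e^{-\lambda}$. For small $c$, this contradicts $\theta\ge-c\omega$.
\end{proof}

\subsection{From a slope bound to a curvature bound}

\begin{prop}\label{prop:graph}
Suppose that for $t\in[t_0,T)$, a continuously moving arc of a solution is the graph of a function $v(\cdot,t)$ on $(-2\rho,2\rho)$ with $|v_x|\le L$. Let $t_0'\in(t_0,T)$. Then all $x$-derivatives of $v_x$ are bounded on $[-\rho,\rho]\times[t_0',T)$, in terms of $\rho$, $L$ and $t_0'-t_0$. Moreover, $v$ converges smoothly on $[-\rho,\rho]$ as $t\uparrow T$.
\end{prop}
\begin{proof}
Given $(x_1,t_1)$, let $Q_r=[x_1-r,x_1+r]\times[t_1-r^2,t_1]$.

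\emph{Step 1: decay of the oscillation.} Put $R=(2M+7)\sqrt{1+L^2}$ and $\Lambda=R+M+4$, and let $c$ be given by Lemma~\ref{lem:barrier}. Suppose that $r$ is good at $t_1$ and that $Q_{\Lambda r}$ lies in the domain. Let $\theta^\pm$ be the extreme values of $\theta$ on $Q_{\Lambda r}$, and let $2\omega=\theta^+-\theta^-$. We claim that
\begin{equation}\label{eq:decay}
\text{either}\quad c\omega<r\quad\text{or}\quad\osc_{Q_{r/2}}\theta\le(1-c/2)\osc_{Q_{\Lambda r}}\theta\;.
\end{equation}
Otherwise $Q_{r/2}$ contains a point $P^+$ with $\theta>\theta^+-c\omega$ and a point $P^-$ with $\theta<\theta^-+c\omega$. By symmetry, assume that $P^+$ is not later than $P^-$.

Work in the rectangle $\{|x-x_1|<\Lambda r,\ t\ge t_1-r^2\}$. Let $U^\pm$ be the component of $P^\pm$ in the set where $|\theta-\theta^\pm|<\omega$ and $t$ does not exceed the time of $P^\pm$. These two sets are disjoint.

By Lemma~\ref{lem:barrier} with $\xi=\pm R$, the set $U^+$ meets the bottom of the rectangle on both sides of the interval $\{|x-x_1|\le(M+3)r\}$. By the same lemma with $\xi=0$, the set $U^-$ meets the bottom inside this interval. A path in $U^+$ joining the first two points must cross a path in $U^-$ joining the third point to $P^-$. This contradiction proves \eqref{eq:decay}.

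\emph{Step 2: H\"older continuity.} By Lemma~\ref{lem:good}, at least $n/4$ of the dyadic scales between $2^{-n}$ and $2^{-n/4}$ are good at $t_1$. A fixed proportion of them are separated by factors of at least $2\Lambda$. Iterating \eqref{eq:decay} along these scales, we find $\chi>0$ such that
\begin{equation}\label{eq:holder}
\osc_{Q_r}\theta\lesssim r^\chi\;.
\end{equation}
This is uniform over $(x_1,t_1)\in\mathcal{R}=[-\frac32\rho,\frac32\rho]\times[\frac12(t_0+t_0'),T')$ and $T'<T$.

\emph{Step 3: the curvature bound.} Let $d$ be the parabolic distance to the parabolic boundary of $\mathcal{R}$. Suppose that the maximum $N$ of $d|\kappa|$ over $\overline{\mathcal{R}}$ is large. Let it be attained at $(x_1,t_1)$, and put $K=|\kappa(x_1,t_1)|$. Then $K\gtrsim N$, $d=N/K$, and $|\kappa|\le2K$ on $Q_{d/2}$.

Choose $\eps\in(0,\chi)$, and then $\nu<\frac12$ with $2\nu(1+\eps)>1$. Put $r=K^{-1-\eps}$. By \eqref{eq:expansion}, for $t\in[t_1-r^2,t_1]$ we have
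\[
\|\Psi_{t,t_1}-\id\|_{\cC^3}\lesssim r^{2\nu}=o(1/K)\;.
\]
Hence, in the frame at $t_1$, the arc is a graph $\tilde v$ over $Q_r$ and \eqref{eq:Gbounds} holds. The function $q=\tilde v_{xx}$ satisfies $|q|\lesssim K$ and
\begin{equation}\label{eq:q}
q_t=\big(G_q\,q_x+G_p\,q+G_v\,\tilde v_x+G_x\big)_x\;.
\end{equation}
Rescale $Q_r$ to unit size and divide $q$ by $K$. The last three terms in the bracket then become $O(Kr)=O(1)$. The De Giorgi--Nash estimate \cite[Chapter~III]{LSU68} gives a uniform H\"older bound for the rescaled function on the smaller cylinder.

So at time $t_1$, the curvature keeps its sign and has size $\gtrsim K$ on an interval of length $\gtrsim r$. The angle therefore varies by $\gtrsim Kr=K^{-\eps}$. This contradicts \eqref{eq:holder} when $K$ is large. Hence $N$ is bounded, uniformly in $T'$.

\emph{Step 4: higher derivatives.} We can now use frames of a fixed duration. Equation \eqref{eq:q} gives a H\"older bound for $\tilde v_{xx}$. Schauder estimates for the $x$-derivatives of \eqref{eq:G} then bound all higher derivatives. In the frame at $T$ their time derivatives are bounded, which gives the convergence.
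\end{proof}

\section{The first singular time -- proof of Theorem~\ref{thm:sing}}\label{sec:sing}

Let $T\ge\tau$ be the maximal existence time as an immersed curve. If $\tau<T$, then $\Gamma_\tau$ is a smooth limit of embedded curves and is not embedded, so (b) holds. In this section we assume that $\tau=T<\infty$.

\subsection{Evolving lines}

When the coefficients depend on $z$, the angle $\theta$ does not satisfy the maximum principle. We replace it by a function that does.

Fix $t_*<T$. For $\beta\in\RR$, let $\lL_\beta$ be the family of solutions that start at time $t_*$ from the parallel lines with angle $\beta$. We call these solutions \emph{leaves}, and we label them by the initial value of $z\cdot\n(\beta)$.

If $T-t_*$ is small, all leaves exist on $[t_*,T]$ and stay as close as we like to their initial positions. The same is true of their variations. (Rotating a line about one of its points is a variation of linear growth, and it is estimated with the corresponding weight.) Hence each $\lL_\beta$ foliates the plane at every time. Moreover, each $(z,\theta)$ lies on the lift of exactly one leaf. Let $\Theta(z,\theta,t)$ be the value of $\beta$ for that leaf. The function $\Theta-\theta$ is uniformly continuous, has bounded derivatives in $(z,\theta)$, and is as small as we like in $\cC^1$. If the noise is odd, then
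\begin{equation}\label{eq:Thetaodd}
\Theta(z,\theta+\pi,t)=\Theta(z,\theta,t)+\pi\;.
\end{equation}

\begin{lem}\label{lem:Theta}
Along any solution, $\Theta$ satisfies an equation of the form \eqref{eq:lin} in each frame. If a point of the solution moves continuously with $\Theta=\beta$ and $\Theta_u\neq0$, then the label of the leaf of $\lL_\beta$ through it is strictly monotone in time. It increases if the point is a local minimum of the label along the curve, and decreases if it is a local maximum.
\end{lem}
\begin{proof}
In a frame and in graph coordinates, write $\Theta=\tilde\Theta(t,x,v,v_x)$. Then $\Theta_x=\tilde\Theta_p\,(v_{xx}-q^*)$, where $q^*$ is the second derivative of the tangent leaf. The terms containing $v_{xxx}$ cancel in $\Theta_t-G_q\Theta_{xx}$. What remains is a smooth function of $(x,v,v_x,v_{xx})$. It vanishes when $v_{xx}=q^*$, because $\Theta$ is constant along each leaf. So it is a smooth multiple of $\Theta_x$.

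At a point as in the statement, the curve and the leaf are tangent and have different curvatures. Since $G_q>0$, their normal velocities in the frame differ in the same sense. This gives the monotonicity.
\end{proof}

We call a point of $\Gamma_t$ a \emph{$\beta$-point} if $\Theta\in\beta+\pi\ZZ$ there.

\begin{lem}\label{lem:levels}
The curves $\Gamma_t$ converge in the Hausdorff distance as $t\uparrow T$. Moreover, there is a $\pi$-periodic set $\gG\subset\RR$ of full measure such that every $\beta\in\gG$ has the following properties.
\begin{itemize}
\item[(i)] For $t$ near $T$, the $\beta$-points are finite and constant in number, satisfy $\Theta_u\ne0$, and move continuously.
\item[(ii)] Each $\beta$-point converges in $\RR^2$ as $t\uparrow T$.
\item[(iii)] On the arc between two consecutive $\beta$-points, the maximum of $\operatorname{dist}(\Theta,\beta+\pi\ZZ)$ stays bounded away from zero as $t\uparrow T$.
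\end{itemize}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:discs}, the curves stay in a bounded set, and any two subsequential Hausdorff limits contain each other. So they converge to a compact set $\Gamma_T$.

(i) In a frame, all $u$-derivatives of $\Theta$ are $\cC^1$ in time. We first show that the values of $\Theta$ on $D=\{\Theta_u=\Theta_{uu}=0\}$ form a null set. The part of $D$ where $\Theta_{uuu}\ne0$ lies on countably many $\cC^1$ curves $\{\Theta_{uu}=0\}$. By \eqref{eq:lin}, the derivative of $\Theta$ along these curves vanishes on $D$, so Sard's theorem in one variable applies. Around a point of the remaining part, \eqref{eq:lin} shows that $\Theta$ oscillates by $O(\rho^4)$ on a box of size $\rho\times\rho^2$. A compact set is covered by $O(\rho^{-3})$ such boxes, so these values also form a null set.

Now let $\beta+\pi\ZZ$ avoid these values and the critical values at time $t_*$. There are finitely many $\beta$-points at time $t_*$. At a later $\beta$-point with $\Theta_u=0$, we have $\Theta_t=A\Theta_{uu}\ne0$, so two $\beta$-points merge and disappear. This can happen only finitely many times.

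(ii) Cut $\Gamma_t$ at the points where $\Theta\in\beta_0+\frac\pi8\ZZ$, with $\beta_0$ generic. By (i), we get a bounded number of Lipschitz graphs. Hence $\Gamma_T$ has finite length. By Lemma~\ref{lem:Theta}, a $\beta$-point lies on a leaf whose label converges. Its accumulation set is thus a connected subset of a leaf at time $T$, and is contained in $\Gamma_T$. If it is not a point, then $\Gamma_T$ contains an arc of that leaf. Leaves of different foliations never share an oriented tangent. So a set of finite length contains such arcs for only countably many $\beta$.

(iii) The claim is clear if the values of $\Theta$ at the two ends differ. Otherwise we may assume that both equal $\beta$ and, by symmetry, that $\Theta>\beta$ in between. The maximum of $\Theta$ on the arc is non-increasing. Call the arc bad if this maximum tends to $\beta$. Fix a rational $t_1<T$, and consider the levels for which (i) holds on $[t_1,T)$. Two bad arcs at such levels $\beta<\beta'$ are disjoint at time $t_1$. Otherwise the second would lie inside the first at all later times, and the first would not be bad. Hence only countably many levels have a bad arc.
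\end{proof}

\subsection{Junctions}\label{sec:junctions}

Fix $\beta_0$ with $\beta_0+\frac\pi8\ZZ\subset\gG$. For $t$ near $T$, cut $\Gamma_t$ into pieces at the points where $\Theta\in\beta_0+\frac\pi8\ZZ$. Each piece is a graph of slope at most one over a fixed direction, and its endpoints converge. If the two limits agree, the piece collapses to a point. Otherwise it converges smoothly away from its endpoints, by Proposition~\ref{prop:graph}. If all pieces collapse, then (a) holds. We assume that this is not the case.

A \emph{junction} is the part of the curve between two successive non-collapsing pieces. It is either a cut point or a chain of collapsing pieces, and it converges to a point $z_0$. For small $\eta>0$, let $I^\eta_t$ be the junction together with the parts of the two adjacent graphs whose abscissa is within $\eta$ of that of $z_0$. Set
\[
\theta^+=\lim_{\eta\to0}\limsup_{t\uparrow T}\max_{I^\eta_t}\theta\;,\qquad\theta^-=\lim_{\eta\to0}\liminf_{t\uparrow T}\min_{I^\eta_t}\theta\;.
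\]
Both are finite. If $\theta^+-\theta^-<\pi$, then for small $\eta$ and $t$ near $T$, the arc $I^\eta_t$ is a graph of bounded slope over a fixed direction. By Proposition~\ref{prop:graph}, it converges smoothly near $z_0$. We call the junction \emph{singular} if $\theta^+-\theta^-\ge\pi$. Since $T$ is maximal, at least one junction is singular.

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Let $S$ be the set of limit points of the singular junctions. It remains to find the two strands at such a junction.

Fix a small $\eps>0$ and a large $R$, and let $c$ be given by Lemma~\ref{lem:barrier}. Choose $\beta\in\gG$ of the form $\Theta(z_0,\vartheta,T)$ with $\vartheta\in(\theta^+-\eps,\theta^+-\eps/2)$. Take $\eta$ small and $t$ near $T$. The set $\{\Theta>\beta\}$ in $I^\eta_t$ then consists of finitely many continuously moving arcs, on which $|\theta-\theta^+|\le\eps$. At an endpoint of one of these arcs, either $\theta\le\theta^+-\eps/2$ or we are at an endpoint of $I^\eta_t$. One of the arcs, say $U_t$, contains points $p_n\to z_0$ at times $t_n\uparrow T$ with $\theta\to\theta^+$.

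Let $r$ be a small scale that is good at $T$. By the definition of $\theta^+$, we have $\theta\le\theta^*:=\theta^++c\eps/4$ on the part of $U_t$ within distance $(R+M+3)r$ of $z_0$, for all $t\in[T-r^2,T)$. Apply Lemma~\ref{lem:barrier} at $p_n$, with $n$ large, $t_0=T-r^2$ and $\omega=\eps/2$. It shows that $U_{T-r^2}$ passes within $(M+3)r$ of the three points $z_0+\xi r\,\e(\theta^*)$, $\xi\in\{0,\pm R\}$.

The same argument applies to $\theta^-$ at the same scale. The two arcs obtained are disjoint, because the ranges of $\theta$ on them are disjoint and $\Gamma_t$ is embedded. Now let $\eps\to0$ and $R\to\infty$ along a diagonal sequence of good scales. A subsequence of the rescaled arcs converges in $\cC^1_{\mathrm{loc}}$ to two lines, with angles $\theta^+$ and $\theta^-$. Disjoint arcs cannot converge to crossing lines, so the lines are parallel.
\end{proof}

\section{Grayson's theorem -- proof of Theorem~\ref{thm:main}}\label{sec:odd}

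Until Section~\ref{sec:converse}, we assume that the noise is odd. Lemma~\ref{lem:comparison}, applied to the two strands at a first self-contact, excludes (b). We suppose that a singular junction with limit point $z_0$ exists, and derive a contradiction.

\subsection{Branches at a singular junction}

The two pieces adjacent to the junction converge to two arcs that end at $z_0$. We call them the \emph{end arcs}. By Lemma~\ref{lem:levels}, for each $\beta\in\gG$ the function $\Theta-\beta$ does not change sign on an end arc near $z_0$. So $\Theta$ has limits $\Theta_1$ and $\Theta_2$ at $z_0$ along the two end arcs. Let $\gG'$ be $\gG$ with the sets $\Theta_i+\pi\ZZ$ removed.

For $\beta\in\gG'$, let $k(\beta)-1$ be the number of $\beta$-points on $I^\eta_t$, for small $\eta$ and $t$ near $T$. All of these points converge to $z_0$. We have $k(\beta)\ge2$. Indeed, if there were no $\beta$-point, the maximum principle would keep $\Theta$ in a compact subset of an interval of $\RR\setminus(\beta+\pi\ZZ)$. By \eqref{eq:Thetaodd}, this would give $\theta^+-\theta^-<\pi$.

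Let $k=\min_{\gG'}k(\beta)$. After a rotation, we may assume that the minimum is attained at $\beta=\pi/2$. We call the leaves of $\lL_{\pi/2}$ \emph{vertical}. From now on $x=x(z,t)$ denotes the label of the vertical leaf through $z$, with sign and origin chosen so that it increases to the right and $x(z_0,T)=0$. At each time, $x$ and the Euclidean ordinate $y$ are coordinates on the plane.

Near $z_0$, the end arcs are graphs over $x$. Fix a small $\delta>0$, and let $I_t$ be the arc containing the junction whose endpoints are the first points with $|x|=\delta$ on either side. For $t$ near $T$ it has exactly $k-1$ vertical tangencies, which we call \emph{tips}. They divide $I_t$ into $k$ \emph{branches}, each a graph over $x$. We record two facts.
\begin{itemize}
\item Every branch crosses $\{x=0\}$. Indeed, by Lemma~\ref{lem:Theta} and oddness, the local minima of $x$ along $I_t$ increase strictly to $0$, and the local maxima decrease strictly to $0$.
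\item The endpoints of $I_t$ converge to distinct points $q_1,q_2$. For odd $k$ they lie on opposite sides of $\{x=0\}$. For even $k$ they lie on the same side. In that case $q_1=q_2$ would contradict Lemma~\ref{lem:comparison}, since the two end branches are disjoint for $t<T$ and are smooth up to time $T$ near $|x|=\delta$.
\end{itemize}

\subsection{Auxiliary solutions}

Let $t_0$ be close to $T$. Let $\zeta$ be a smooth function that is constant near $+\infty$ and near $-\infty$. Denote by $Z_t$ the solution that starts at time $t_0$ from the graph $y=\zeta(x)$.

This solution exists on $[t_0,T]$, however steep $\zeta$ is. To see this, note that $\Theta$ initially takes values in a compact subset of $(-\frac\pi2,\frac\pi2)$ on $Z$. By Lemma~\ref{lem:Theta}, it continues to do so. Thus $Z_t$ remains a graph over $x$ with bounded slope, and by Lemma~\ref{lem:discs} its height is uniformly continuous in time. In space-time neighbourhoods of a fixed size, it is therefore a Lipschitz graph over a fixed direction. Proposition~\ref{prop:graph} bounds its curvature and all derivatives of the curvature.

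The solutions that start from $\zeta+\mu$, $\mu\in\RR$, have a positive variation $w_0$ in $\mu$. By Lemma~\ref{lem:discs}, their heights differ from $\mu$ by a bounded amount. So they foliate the plane. Let $X(z,t)$ be the value of $\mu$ for the solution through $z$. Then $Z_t=\{X=0\}$. We regard $X$ as a function along $\Gamma$. Since the noise is odd, Lemma~\ref{lem:comparison} gives the following strong maximum principle.
\begin{itemize}
\item[(MP)] If $X$ attains at $(u_1,t_1)$ its maximum or minimum over a backward neighbourhood of $(u_1,t_1)$, then it is constant on a smaller backward neighbourhood.
\end{itemize}

The first lemma below is the usual Sturmian argument, as in \cite{Mat82}.

\begin{lem}\label{lem:sturm}
If $Z_t$ avoids the endpoints of $I_t$ for all $t\in[t_0,t_1]$, then $X$ has at least as many sign changes on $I_{t_0}$ as on $I_{t_1}$.
\end{lem}
\begin{proof}
Consider the components of $\{X\ne0\}$ in the strip swept out by $I_t$ for $t\in[t_0,t_1]$. Every component meets the bottom or a side. Otherwise we could apply (MP) at the earliest point where $|X|$ is maximal on it. A component that meets a side contains that side, and so it also meets the bottom. Given points at time $t_1$ with alternating signs, join each of them to the bottom within its component. Consecutive paths are disjoint, so the order of the points is preserved.
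\end{proof}

\begin{lem}\label{lem:many}
Suppose that $Z_T$ passes through $z_0$, and that $\Theta=\beta\in\gG'$ on $Z_T$ at that point. Then $X$ has at least $k$ sign changes on $I_t$ for all $t$ near $T$.
\end{lem}
\begin{proof}
Put $k'=k(\beta)\ge k$. The $\beta$-points divide $I^\eta_t$ into $k'$ arcs, on which $\sin(\Theta-\beta)$ has alternating signs. We choose a continuously moving point $p_i(t)$ on each arc. On the first and last arc, we take the endpoint of $I^\eta_t$. On each other arc, Lemma~\ref{lem:levels}(iii) allows us to take a $\beta'$-point for some $\beta'\in\gG$ close to, but different from, $\beta$.

At these points $|\sin(\Theta-\beta)|$ is bounded below, uniformly in small $\eta$. On the other hand, the level curves of $X$ near $(z_0,T)$ have $\Theta$ close to $\beta$. So for small $\eta$ and $t$ near $T$, the derivative $X_s$ is non-zero at $p_1,\dots,p_{k'}$, with alternating signs. We may assume that $X_s(p_1)>0$.

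The maximum of $X$ between $p_1$ and $p_2$ is attained in the interior. By (MP), it is strictly decreasing in time. Its limit is non-negative, because the arc contains a $\beta$-point, which converges to $z_0$. So the maximum is strictly positive. In the same way, the minimum of $X$ between $p_2$ and $p_3$ is strictly negative, and so on. This gives $k'-1$ points at which $X$ alternates in sign.

Finally, $X$ is strictly monotone along each end arc near $z_0$, and vanishes at $z_0$. Hence $X(p_1)<0$ for $t$ near $T$, and $X(p_{k'})$ has the sign of $X_s(p_{k'})$. Altogether we have $k'+1$ points with alternating signs.
\end{proof}

\subsection{A solution through the singular point with few crossings}

Let $D_0,D_1,D_2$ be the closed discs of radius $2\rho$ about $z_0,q_1,q_2$. Choose $\rho$ small, and then $t_0$ close to $T$, so that the following hold.
\begin{itemize}
\item We have $T-t_0<\delta(\rho)$, with $\delta(\rho)$ as in Lemma~\ref{lem:discs}. For $t\ge t_0$, the endpoints of $I_t$ are within $\rho/2$ of $q_1$ and $q_2$.
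\item At time $t_0$, the tips and $D_0$ lie in $\{|x|<\delta/4\}$, while $D_1$ and $D_2$ lie in $\{\delta/2<|x|<2\delta\}$.
\item If $k$ is even, then at time $t_0$ the upper end branch and its disc lie above the lower end branch and its disc.
\end{itemize}

\begin{lem}\label{lem:sweep}
There is a smooth family $(\zeta^\sigma)_{\sigma\in[0,k+1]}$ of functions, each constant near $\pm\infty$, with the following properties.
\begin{itemize}
\item[(i)] The function $y-\zeta^\sigma(x)$ has at most $k-1$ sign changes on $I_{t_0}$.
\item[(ii)] The graph of $\zeta^\sigma$ avoids $D_1$ and $D_2$.
\item[(iii)] The graph of $\zeta^0$ passes below $D_0$, and that of $\zeta^{k+1}$ passes above $D_0$.
\end{itemize}
\end{lem}
\begin{proof}
We obtain the graphs as level sets of a function $Y$ with $\partial_yY>0$.

\emph{Step 1: ranks.} Number the branches $1,\dots,k$ along the arc. Let $b_i\in\{1,\dots,k\}$ be the rank of the $i$-th branch on $\{x=0\}$, counted from the bottom. The branches do not cross, so they have this order on every vertical leaf. We also assign values $b_0$ and $b_{k+1}$ to the two endpoints. If $k$ is even, the upper endpoint gets $k+2$ and the lower one gets $-1$. If $k$ is odd, both get $k+2$ when $b_1>b_2$, and both get $-1$ when $b_1<b_2$.

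Let $\sigma\in[0,k+1]$. We claim that the sequence $(b_i-\sigma)_{i=0}^{k+1}$ has at most $k-1$ sign changes. By the choice of the end values, the number of sign changes has the parity of $k+1$. So we need only exclude full alternation. Suppose that $b_0=k+2$; the other case is symmetric. Full alternation would give $b_1<\sigma<b_i$ for all even $i\le k$. For even $k$ this contradicts $b_1>b_k$, and for odd $k$ it contradicts $b_1>b_2$.

\emph{Step 2: definition of $Y$ on $I_{t_0}$.} Put $Y=b_i$ on the $i$-th branch, with two modifications. On each end branch, let $Y$ pass smoothly and monotonically to the value of the endpoint within $\{\delta/4\le|x|\le\delta/2\}$. On a short sub-arc around each tip, let $Y$ pass from one rank to the other as a smooth increasing function of $y$, with positive derivative at the tip.

A branch whose rank lies between those of the two branches at a tip is trapped between them. It therefore ends strictly before it reaches the vertical leaf of that tip. So if the sub-arcs are short enough, $Y$ is strictly increasing in $y$ on the intersection of $I_{t_0}$ with each vertical leaf.

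\emph{Step 3: extension.} We extend $Y$ smoothly to the plane so that $\partial_yY>0$, $Y=y$ outside a compact set, and $0<Y<k+1$ on $D_0$. We also require $Y>k+1$ on the disc of an endpoint with value $k+2$, and $Y<0$ on the disc of an endpoint with value $-1$. By Step~2 and the choice of the discs, such an extension exists on a thin strip around each vertical leaf. All the conditions are convex, so these extensions can be glued by a partition of unity in $x$.

Let $\zeta^\sigma$ be the function whose graph is $\{Y=\sigma\}$. Properties (ii) and (iii) follow from Step~3. Along $I_{t_0}$, the function $Y$ runs through $b_0,\dots,b_{k+1}$ and is monotone between consecutive values. So (i) follows from Step~1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $Z^\sigma$ be the solution that starts from $\zeta^\sigma$. By Lemma~\ref{lem:sweep}(iii) and Lemma~\ref{lem:discs}, the curve $Z^0_T$ passes below $z_0$ and $Z^{k+1}_T$ passes above it. Hence $Z^\sigma_T$ passes through $z_0$ for some $\sigma$. We now adjust its direction at $z_0$, without changing the initial curve on $\{|x|\le2\delta\}$.

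Let $\psi_+$ and $\psi_-$ be smooth non-decreasing functions. We take $\psi_+=0$ on $\{x\le2\delta\}$ and $\psi_+=1$ near $+\infty$, and $\psi_-=0$ on $\{x\ge-2\delta\}$ and $\psi_-=-1$ near $-\infty$. For small $\lambda=(\lambda_+,\lambda_-)$, consider the solution that starts from
\[
\zeta^\sigma+\lambda_+\psi_++\lambda_-\psi_-\;.
\]
Let $X$ be the function associated with $\zeta^\sigma$, and write this solution at time $T$ as $\{X=g_\lambda(x)\}$.

The derivatives $f_\pm=\partial_{\lambda_\pm}g_\lambda|_{\lambda=0}$ are the ratios of the corresponding variations to $w_0$. These ratios solve \eqref{eq:lin} with initial data $\psi_\pm$. The strong maximum principle, applied to them and to their derivatives, gives
\[
f_+>0>f_-\;,\qquad f_+'>0\;,\qquad f_-'>0\;.
\]
Hence $f_+f_-'-f_-f_+'>0$, and $\lambda\mapsto(g_\lambda(0),g_\lambda'(0))$ is a local diffeomorphism. The set $\gG'$ is dense. So we can choose $\lambda$ such that the solution passes through $z_0$ at time $T$, with $\Theta\in\gG'$ at that point.

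Call this solution $Z$, and let $X$ now denote the function associated with it. By Lemma~\ref{lem:sweep}(ii) and Lemma~\ref{lem:discs}, $Z_t$ avoids the endpoints of $I_t$ for all $t\in[t_0,T)$. By Lemmas~\ref{lem:many} and~\ref{lem:sturm}, $X$ has at least $k$ sign changes on $I_{t_0}$. By Lemma~\ref{lem:sweep}(i), it has at most $k-1$. So no singular junction exists, and only alternative (a) remains.
\end{proof}

\subsection{Necessity of oddness}\label{sec:converse}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
After a rigid motion, we may assume that the vector $\bar h$ with components $\bar h_j=h_j(0,0)+h_j(0,\pi)$ is non-zero. We return to Euclidean coordinates. For small $\delta>0$, choose embedded dumbbell-shaped curves $\Gamma^\delta_0$ that contain the segment $[-1,1]\times\{\delta\}$ with $\theta=0$ and the segment $[-1,1]\times\{0\}$ with $\theta=\pi$. We choose them so that the curvature and each of its derivatives are bounded uniformly in $\delta$.

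The solutions exist as immersed curves up to a random time $t_1>0$ that does not depend on $\delta$. In the frame at time $0$ they move by $O(t)$. So by \eqref{eq:expansion}, after decreasing $t_1$, the two segments evolve as graphs near $x=0$. The height of the first minus the height of the second at $x=0$ is
\[
\delta+\bar h\cdot W_t+O\big(t^{2\nu}+\delta|W_t|\big)\;,
\]
uniformly in $\delta$. Since $2\nu>\frac12$, the law of the iterated logarithm gives, almost surely, a time $t<t_1$ at which this expression is negative for all sufficiently small $\delta$. For such $\delta$, the two graphs have met before time $t$, while the solution is still smooth. Hence the probability of (b) tends to one as $\delta\to0$.
\end{proof}

\end{document}
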